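\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\ZZ{\mathbb Z[\tfrac12]}
\newcommand\EE{\mathbb E}
\newcommand\LL{\mathbb L}
\newcommand\cO{\mathcal O}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cW{\mathcal W}
\newcommand\g{\mathfrak g}
\newcommand\gl{\mathfrak{gl}}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\newcommand\td{\mathrm{td}}
\newcommand\ch{\mathrm{ch}}
\newcommand\rk{\operatorname{rank}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Sym{\operatorname{Sym}}
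\newcommand\git{/\!/}
\newcommand\se{\sqrt e\,}
\newcommand\wh{\widehat}
\newcommand\To{\longrightarrow}

\begin{document}

\title[Virtual cycles for semistable sheaves]{Virtual cycles for semistable sheaves on Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh and Thomas defined an algebraic virtual cycle, with $\ZZ$ coefficients, on moduli spaces of sheaves on a Calabi-Yau 4-fold. They assume that all semistable sheaves are stable.

We allow strictly semistable sheaves. If the polarisation is generic and the real virtual dimension is not 2, the Gieseker moduli space still has a canonical, deformation invariant virtual cycle with $\ZZ$ coefficients. The main step is to define a localised square root Euler class on a GIT quotient to which the orthogonal bundle does not descend.

For every Chern character and polarisation, the virtual cycle, the twisted virtual structure sheaf and the Riemann-Roch formula extend once the multiplicity of the sheaves is inverted. We show that in virtual dimension 2 the resulting cycle can have odd denominators.
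\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a smooth connected complex projective 4-fold $(X,\cO_X(1))$, a trivialisation of $K_X$ and a nonzero Chern character $c$. Write $\cM$ for the stack of Gieseker semistable sheaves of class $c$, write $M$ for its projective moduli space, and $M^s\subseteq M$ for the stable locus. We take the real virtual dimension
$$
\vd\ :=\ 2-\chi(c,c)
$$
to be even, since in the odd case the classes below are zero by convention. We also fix an orientation of $\cM$.\footnote{By Joyce-Upmeier \cite{JU}, one exists if $\int_X\bar a\cup\mathrm{Sq}^2\bar a=0$ for the mod 2 reduction $\bar a$ of every $a\in H^3(X,\mathbb Z)$.}

Following the real construction of Borisov-Joyce \cite{BJ}, Oh and Thomas \cite{OT} defined classes
$$
[M^s]^\vir\in A_{\vd/2}\big(M^s,\ZZ\big),\qquad\wh\cO^{\,\vir}_{M^s}\in K_0\big(M^s,\ZZ\big).
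$$
Under their standing assumption $M^s=M$ these give deformation invariant counts of sheaves. When $M^s\ne M$ they live on a space which need not be compact, and the problem is to extend them canonically over $M$.

\subsection*{Pairs}
The established way to handle strictly semistable sheaves is to rigidify them with a section. One then integrates over the space of pairs, inserting the Euler class of the relative tangent bundle \cite{Mo,JS,Jo}. For Calabi-Yau 4-folds this was carried out by Bojko-Kuhn-Liu-Thimm \cite{BKLT}, who use Jouanolou's trick to put virtual classes on the spaces of pairs. They obtain invariants in the homology and $K$-homology of the moduli stack, and prove wall-crossing formulae for them.

These invariants are rational by construction. For $\alpha\in K^0(X)$ set
$$
\langle\alpha,c\rangle\ :=\ \chi(F\otimes\alpha),\qquad F\in\cM.
$$
Sections of $F\otimes\alpha$ count each stable sheaf $\langle\alpha,c\rangle$ times, so one has to divide by this number. If $c$ is $d$ times the class of a sheaf then $d$ divides $\langle\alpha,c\rangle$ for every $\alpha$, so no choice of $\alpha$ avoids denominators. We show that, for generic polarisations and $\vd\ne2$, the division can nonetheless be done canonically in the Chow group with $\ZZ$ coefficients.

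\subsection*{Euler classes on quotients}
After pulling back to an affine bundle over $M$, we will write $\cM$ as the zero locus of an invariant isotropic section $s$ of an $SO(2n,\C)$ bundle $E$ on a smooth affine $G$-variety $V$, modulo $G$. The bundle $E$ descends only to an open subset of $V\git G$. It can be extended over a space which is proper over $V\git G$, and we must show that the resulting class does not depend on the extension.

The reason is that the strictly semistable strata of $M$ have small \emph{virtual} dimension, although their actual dimension may be large. Estimates of this kind underlie the work of Meinhardt-Reineke on quiver moduli \cite{MR}. For ordinary Euler classes on orbifolds, Fukaya-Ono \cite{FO} and Bai-Xu \cite{BX} obtain integral cycles from equivariant perturbations of $s$. We borrow their idea of working with a universal family of equivariant sections. However, an isotropic section cannot be perturbed freely. Our substitute is the variety
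$$
\big\{(v,a)\in E\oplus\mathfrak{so}(E)\ \colon\ q(v,a^iv)=0\ \text{ for all }i\ge0\big\}.
$$
It has codimension $n$, half the rank of $E$. Since its equations are invariant functions, it has an analogue over the whole of $V\git G$. On that analogue our virtual dimension count becomes an actual one.

\subsection*{Results}
We first put the method of pairs in the form we need. This is a version in the Chow group and $K$-theory of $M$ of constructions in \cite{Jo,BKLT}. It requires no hypothesis on $c$ or $\cO_X(1)$.

\begin{ThmA}
For each $\alpha\in K^0(X)$ there are classes
$$
[M]^\vir_\alpha\in A_{\vd/2}\big(M,\ZZ\big),\qquad\wh\cO^{\,\vir}_{M,\alpha}\in K_0\big(M,\ZZ\big)
$$
which are linear in $\alpha$, independent of choices and deformation invariant. On $M^s$ they restrict to $\langle\alpha,c\rangle$ times the classes of Oh-Thomas. Over $\Q$ they satisfy
$$
\tau_M\big(\wh\cO^{\,\vir}_{M,\alpha}\big)\ =\ \sqrt\td\,(T^\vir)\cap[M]^\vir_\alpha,
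$$
where the cap product is taken on the space of pairs, as in \eqref{RR}.
\end{ThmA}

For $\alpha=(\cO_X(1)-\cO_X)^{\dim F}$ the number $m=\langle\alpha,c\rangle$ is the multiplicity of $F$. Dividing by it extends the main theorem of \cite{OT} to all Chern characters and polarisations, with $\mathbb Z[\frac1{2m}]$ coefficients.

Our main result removes the denominator from the cycle. Call $\cM$ \emph{generic} if each stable factor of each sheaf in $\cM$ is numerically a rational multiple of $c$. This is automatic if the Hilbert polynomial determines the numerical class, as it does on a very general sextic.

\begin{ThmB}
Suppose that $\cM$ is generic and $\vd\ne2$. There is a class
$$
[M]^\vir\ \in\ A_{\vd/2}\big(M,\ZZ\big)
$$
which is independent of choices, deformation invariant, and restricts on $M^s$ to the Oh-Thomas cycle. It satisfies
\begin{equation}\label{divide}
[M]^\vir_\alpha\ =\ \langle\alpha,c\rangle\,[M]^\vir\qquad\text{for all }\alpha\in K^0(X).
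\end{equation}
\end{ThmB}

In particular the integral over $[M]^\vir_\alpha$ of any integral cohomology class on $M$ is divisible in $\ZZ$ by $\langle\alpha,c\rangle$, with no multiple cover corrections. If $\cM$ is not generic, a perturbation of the stability condition makes it so. Theorem B then applies to a projective scheme over $M$ which is isomorphic to $M$ over $M^s$; see Proposition \ref{perturb}.

The remaining hypothesis cannot be dropped. In Section \ref{two} we give a generic example with $\vd=2$ in which \eqref{divide} has no solution. We do not determine whether a multiple cover correction restores integrality in that dimension. Nor do we prove a $K$-theoretic analogue of Theorem B.

\medskip\noindent\textbf{Notation.}
Schemes are quasi-projective over $\C$. From now on $A_*$ and $K_0$ have $\ZZ$ coefficients. We follow \cite{OT} for signs, duals and orientations. In particular, a bundle $W\oplus W^*$, with quadratic form $2\eta(w)$, is oriented so that $W$ is positive. We write $e(W,w)$ for the top Chern class of $W$ localised by a section $w$ \cite[Section 14.1]{F}, and $\LL$ for the truncated cotangent complex. Pullback to an affine bundle is an isomorphism on $A_*$ and $K_0$. We often omit pullbacks of bundles from the notation.

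\section{Square root Euler classes on quotients}\label{quot}

\subsection{Cutting by an isotropic subbundle}
Let $s$ be an isotropic section of an $SO(2n,\C)$ bundle $E$ on a scheme $Z$. Specialisation to the normal cone of $Z(s)$, followed by the square root Gysin map \cite[Definition 3.3]{OT}, gives
$$
\se(E,s)\ \colon\ A_*(Z)\To A_{*-n}(Z(s)).
$$
This operator changes sign with the orientation. It is bivariant, so it commutes with proper pushforward, flat pullback and refined Gysin maps. It also satisfies
\begin{equation}\label{sum}
\se\big(E\oplus W\oplus W^*,(s,w,0)\big)\ =\ \se(E,s)\circ e(W,w).
\end{equation}
For these facts see \cite[Section 3]{OT}, especially Lemmas 3.5 and 3.9 and Proposition 3.7, and \cite[Section 4]{KP}.

\begin{Lemma}\label{cut}
Let $K\subset E$ be an isotropic subbundle. Let $s_1$ be the image of $s$ in $K^*$, and let $s'$ be the induced section of $K^\perp/K$ over $Z(s_1)$. Then, as maps to $A_*(Z(s'))$,
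$$
\se(E,s)\ =\ (-1)^{\rk K}\se(K^\perp/K,s')\circ e(K^*,s_1).
$$
\end{Lemma}

\begin{proof}
By Jouanolou's trick \cite{J} we may assume $Z$ is affine. Then $E=K\oplus K^\perp/K\oplus K^*$ and $s=(s_0,s',s_1)$. On
$$
\{(t,y)\in\C\times K^*\ \colon\ ty=s_1\}
$$
the section $(ts_0,s',y)$ of $E$ is isotropic, and its zeros lie in $\C\times Z(s_1,s')$. Given a subvariety $\Gamma\subseteq Z$, apply the localised class of this section to the closure of $\C^*\times\Gamma$. The result has the same Gysin restriction to $t=1$ and to $t=0$. The first is $\se(E,s)[\Gamma]$. The second is $\se(E,(0,s',y))$ applied to the normal cone of $Z(s_1)\cap\Gamma\subseteq\Gamma$. Now use \eqref{sum} with $W=K^*$, which has sign $(-1)^{\rk K}$ in $K\oplus K^*$.
\end{proof}

\subsection{Models}
Let a reductive group $G$ act on a smooth affine scheme $V$ of pure dimension. Let $(E,q)$ be an equivariant $SO(2n,\C)$ bundle on $V$ with $n\ge1$, and let $s$ be an invariant isotropic section. For the rest of this section set
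$$
U:=V\git G,\quad M:=Z(s)\git G,\quad\cE:=\Gamma(E)^G,\quad k:=\dim V-\dim G-n.
$$
Thus $\cE$ is a finite $\cO(U)$-module with an $\cO(U)$-valued form $q$. Since taking invariants is exact, the ideal of $M\subseteq U$ is $q(s,\cE)$.

Let $U^\circ\subseteq U$ be the open set of closed orbits with trivial stabiliser. Over it $V$ is a principal bundle, so $E$ descends to a bundle $E^\circ$ on $U^\circ$.

\begin{Def}
A \emph{model} consists of a projective morphism $f\colon Z\to U$, an $SO(2n,\C)$ bundle $\wh E$ on $Z$, a map $\xi\colon f^*\cE\to\wh E$ preserving the forms, and a class $\beta\in A_{k+n}(Z)$. Over $U^\circ$ the map $\xi$ is necessarily an isomorphism $f^*E^\circ\cong\wh E$, and we require it to preserve orientations. The model has \emph{degree} $\lambda$ if $f_*\beta|_{U^\circ}=\lambda[U^\circ]$.
\end{Def}

Wherever $\xi s$ vanishes, so does $q(s,\cE)$. Hence a model defines a class
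$$
[\beta]\ :=\ f_*\,\se(\wh E,\xi s)\,\beta\ \in\ A_k(M),
$$
which depends only on the model over a neighbourhood of $M$.

Fix a finite dimensional vector space $P$, a linear map $P\to\cE$ whose image generates $\cE$, and a vector $\sigma\in P$ mapping to $s$. Let $b$ be the induced symmetric form on $P\otimes\cO_U$. The next construction is an orthogonal version of the Nash blow up.

\begin{Prop}\label{nash}
There is a model of degree 1.
\end{Prop}

\begin{proof}
Send a positive maximal isotropic subspace $\Lambda\subset E^\circ_u$ to the quotient $P\to E^\circ_u/\Lambda$. This embeds the bundle of such subspaces in $U^\circ\times\mathrm{Gr}(P,n)$. Let $Z$ be its reduced closure in $U\times\mathrm{Gr}(P,n)$, with tautological sequence $0\to L\to P\to Q\to0$.

By density $b$ vanishes on $L\times L$. The form $b(v,v)+2\eta(v)$ on $P\oplus Q^*$ therefore has radical $\{(l,-b(l,\cdot))\colon l\in L\}$. Its quotient $\wh E$ by this radical is an orthogonal bundle of rank $2n$. We orient it so that $Q^*$ is positive. Over $U^\circ$ the map $P\to\wh E$ identifies $\Lambda\subset E^\circ$ with $Q^*\subset\wh E$. By density again, it factors through $f^*\cE$ on all of $Z$.

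Over $U^\circ$ the fibres of $f$ have tangent bundle $\Lambda^2Q$ and Euler characteristic $2^{n-1}$. So we may take $\beta=2^{1-n}e(\Lambda^2Q)\cap[Z]$.
\end{proof}

\subsection{Independence of the model}
Given $u\in U$, pick a point $x$ in the closed orbit over $u$. Let $H$ be its stabiliser and $S=T_xV/T_x(Gx)$ its normal space. Define
$$
\delta(u)\ :=\ \dim S^H-\tfrac12\dim E_x^H.
$$
By Luna's slice theorem \cite{Lu}, $U$ has a finite stratification on whose strata both terms are constant, and the stratum through $u$ has dimension $\dim S^H$. On $U^\circ$ we have $\delta=k$.

\begin{Def}
We call $(V,E,s)$ \emph{semismall} if $\delta\le k$ on a neighbourhood of $M$. We call it \emph{small} if, in addition, the inequality is strict outside $U^\circ$.
\end{Def}

View $b$ as a map $P\to P^*$, and $a\in\Lambda^2P$ as a map $P^*\to P$. Set $\ell:=\dim(P\oplus\Lambda^2P)$ and
$$
N\ :=\ \big\{(u,v,a)\in U\times P\times\Lambda^2P\ \colon\ b\big(v,(ab)^iv\big)=0\ \text{ for all }i\ge0\big\}.
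$$

\begin{Lemma}\label{dimN}
The part of $N$ over the stratum through $u$ has dimension at most $\delta(u)+\ell$.
\end{Lemma}

\begin{proof}
The space $E_x^H$ is nondegenerate, of dimension $j$ say. The evaluation map $P\to E_x^H$ is onto because $Gx$ is closed. So the fibre of $N$ over $u$ is the preimage, under a linear surjection, of
$$
N_j\ :=\ \big\{(v,a)\in\C^j\times\mathfrak{so}(j)\ \colon\ q(v,a^iv)=0\ \text{ for all }i\ge0\big\}.
$$
For $(v,a)\in N_j$ the vectors $a^iv$ span an $a$-invariant isotropic subspace $L$. The endomorphism which $a$ induces on $L^\perp/L$ lies in a Borel subalgebra. Hence $L$ is contained in an $a$-invariant maximal isotropic subspace $\Lambda$.

The space of all triples $(\Lambda,v,a)$ with $v\in\Lambda$ and $a\Lambda\subseteq\Lambda$ has dimension $\dim\mathfrak{so}(j)+\lfloor j/2\rfloor$. So $N_j$ has codimension at least $j/2$.
\end{proof}

We now show that the class of every model factors through $N$. Consider the section
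$$
\tau\ :=\ \big(v-\sigma,\ -\tfrac12b(v+\sigma,\cdot)\big)
$$
of the trivial orthogonal bundle $P\oplus P^*$ on $U\times P$. Since $b(\sigma,\sigma)=0$, its square is $-b(v,v)$. So $\tau$ is isotropic on $N$. Its zero locus there is $M\times\{\sigma\}\times\Lambda^2P$, and we get an operator
$$
\Phi\ :=\ 0^!_{\Lambda^2P}\circ\se(P\oplus P^*,\tau)\ \colon\ A_{k+\ell}(N)\To A_k(M).
$$

Given a model, let $\rho\colon\widetilde Z\to Z$ be the bundle of positive maximal isotropic subspaces $\Lambda\subset\wh E$. The composition $P\to\wh E\to\Lambda^*$ takes $v$ and $a$ to sections
$$
\bar v\in\Gamma(\Lambda^*),\qquad\bar a\in\Gamma(\Lambda^2\Lambda^*)\qquad\text{over }\ \widetilde Z\times P\times\Lambda^2P.
$$
On their common zero locus, $\xi v$ lies in $\Lambda$ and $\hat a:=\xi a\xi^*\in\mathfrak{so}(\wh E)$ preserves $\Lambda$. Therefore $b(v,(ab)^iv)=q(\xi v,\hat a^i\xi v)=0$, so the zero locus has a proper map $g$ to $N$. Writing $\mathrm{pr}$ for the projection to $Z$, define
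\begin{equation}\label{Theta}
\Theta(\beta):=(-1)^n2^{1-n}\,g_*\,e\big(\Lambda^*\oplus\Lambda^2\Lambda^*,(\bar v,\bar a)\big)\,\mathrm{pr}^*\beta\ \in\ A_{k+\ell}(N).
\end{equation}

\begin{Prop}\label{factor}
For every model, $\Phi(\Theta(\beta))=[\beta]$.
\end{Prop}

\begin{proof}
The section $(\xi v,\tau)$ of $\wh E\oplus P\oplus P^*$ is isotropic on the whole of $\widetilde Z\times P$. We compute its localised class on $\rho^*\beta\times[P]$ by applying Lemma \ref{cut} in two ways.

First take $K=P^*$. Then $s_1=v-\sigma$ cuts out $\widetilde Z$ transversally. The sign in Lemma \ref{cut} cancels the sign of $P^*\subset P\oplus P^*$, leaving $\se(\wh E,\xi s)\rho^*\beta$. Next take $K=\Lambda$, so that $s_1=\bar v$ and $s'=\tau$. Comparing the two gives
$$
(-1)^n\se(P\oplus P^*,\tau)\,e(\Lambda^*,\bar v)\big(\rho^*\beta\times[P]\big)\ =\ \rho^*\se(\wh E,\xi s)\beta
$$
in the Chow group of the preimage of $M$ in $\widetilde Z$.

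By bivariance, $\Phi$ commutes with $g_*$ and with the localised Euler classes in \eqref{Theta}. The operator $0^!_{\Lambda^2P}$ sets $a=0$, which replaces $e(\Lambda^2\Lambda^*,\bar a)$ by the Euler class of the relative tangent bundle $T_\rho=\Lambda^2\Lambda^*$. Hence
$$
\Phi(\Theta(\beta))\ =\ 2^{1-n}f_*\rho_*\big(e(T_\rho)\cap\rho^*\se(\wh E,\xi s)\beta\big).
$$
This is $[\beta]$, as the fibres of $\rho$ have Euler characteristic $2^{n-1}$.
\end{proof}

\begin{Thm}\label{key}
If $(V,E,s)$ is small, there is a unique class $[V,E,s]\in A_k(M)$ such that $[\beta]=\lambda\,[V,E,s]$ for every model of degree $\lambda$. Its restriction to $M\cap U^\circ$ is $\se(E^\circ,s)[U^\circ]$.
\end{Thm}

\begin{proof}
Replace $U$ by an affine neighbourhood of $M$ on which $\delta<k$ outside $U^\circ$. Let $N^\circ$ be the part of $N$ over $U^\circ$. By Lemma \ref{dimN} its complement has dimension less than $k+\ell$, so restriction
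$$
A_{k+\ell}(N)\To A_{k+\ell}(N^\circ)
$$
is an isomorphism.

Over $U^\circ$, all the bundles and sections in \eqref{Theta} are pulled back from the corresponding ones for $E^\circ$. By the projection formula $\Theta(\beta)|_{N^\circ}$ is therefore a linear function of $f_*\beta|_{U^\circ}$. So if $\beta$ has degree $\lambda$ and $\beta_1$ is the model of Proposition \ref{nash}, then $\Theta(\beta)=\lambda\Theta(\beta_1)$. Proposition \ref{factor} gives $[\beta]=\lambda[\beta_1]$. The last claim is again the projection formula.
\end{proof}

\begin{Prop}\label{props}
When all the triples concerned are small, the class $[V,E,s]$
\begin{enumerate}
\item commutes with smooth affine base change on $U$,
\item commutes with Gysin restriction to a fibre of a smooth invariant map from $V$ to a smooth curve,
\item is unchanged on replacing $(V,E,s)$ by its \emph{stabilisation}
$$
\big(\mathrm{Tot}(W),\ E\oplus W\oplus W^*,\ (s,w,0)\big),
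$$
where $W$ is an equivariant bundle on $V$ with tautological section $w$.
\end{enumerate}
\end{Prop}

\begin{proof}
The formation of $U$, $U^\circ$ and $\cE$ commutes with the base changes in (1) and (2). So pulling back a model of degree 1, and applying the flat or Gysin pullback to $\beta$, gives a model of degree 1. Both claims now follow from bivariance.

For (3) set $U'=\mathrm{Tot}(W)\git G$. Let $\cW$ and $\cW'$ be the modules of invariant sections of $W$ and $W^*$ over $\mathrm{Tot}(W)$. Apply the construction of Proposition \ref{nash} to the bundle $E$ on $\mathrm{Tot}(W)$, but take the closure in the product with a second Grassmannian, that of rank $\rk W$ quotients of a space of generators of $\cW$. We obtain $f'\colon Z'\to U'$, a bundle $\wh E$ and a class $\beta'$. We also obtain a locally free quotient $f'^*\cW\to\wh W$ which is an isomorphism over $U'^\circ$.

Elements of $\cW'$ are functionals on $\cW$. By density they factor through $\wh W$. So $\wh E\oplus\wh W\oplus\wh W^*$ and $\beta'$ give a model of degree 1 for the stabilisation. By \eqref{sum} its class is $f'_*\se(\wh E,\xi s)\beta$, where $\beta=e(\wh W,w)\beta'$.

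Let $Z\subseteq Z'$ be the zero locus of $w\in\Gamma(\wh W)$. The functions $\eta(w)$, for $\eta\in\cW'$, generate the ideal of $U\subseteq U'$, so $Z$ maps to $U$. Over $U^\circ$ the scheme $U'$ is the total space of the descent of $W$, so $f'_*\beta|_{U^\circ}=[U^\circ]$. Thus $(Z,\wh E,\xi,\beta)$ is a model of degree 1 for $(V,E,s)$.
\end{proof}

\section{Semistable sheaves via equivariant charts}\label{charts}

We now let $\cM$ be any finite type open substack of the stack of sheaves of class $c$ on $X$ which is oriented and has a quasi-projective good moduli space $M$ \cite{Al}. The automorphism group of a closed point $F\in\cM$ is reductive, so $\End F$ is semisimple and
\begin{equation}\label{poly}
F=\bigoplus\nolimits_i\C^{m_i}\otimes F_i,\qquad\Aut F=\prod\nolimits_iGL(m_i).
\end{equation}
We write $M^s\subseteq M$ for the locus where $\Aut F=\C^*$. We call $\cM$ \emph{generic} if all the $F_i$ which occur are numerically proportional to $c$.

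By a \emph{family} we mean the same data relative to a smooth connected affine curve $B$. That is, we have a smooth projective family $\mathcal X\to B$ with trivialised relative canonical bundle, a flat class $c$ which is Hodge on every fibre, and an oriented relative moduli stack. A class is \emph{deformation invariant} if, in any family whose fibres satisfy the relevant hypotheses, its values on the fibres are the Gysin restrictions of one class on the relative moduli space. In Theorem A we take $\alpha\in K^0(\mathcal X)$.

\subsection{Obstruction theory}
Let $\cF$ be the universal sheaf and $\pi\colon X\times\cM\to\cM$ the projection. The Atiyah class gives an obstruction theory
$$
\EE\ :=\ R\pi_*R\mathcal Hom(\cF,\cF)[3]\To\LL_\cM
$$
of amplitude $[-3,1]$. Its cone lies in degrees $\le-2$. Serre duality gives a symmetric isomorphism $\theta\colon\EE^\vee[2]\to\EE$. We write $T^\vir=\EE^\vee$.

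Suppose $Y\to\cM$ is smooth and $Y$ is embedded in a smooth scheme with ideal $I$. The square of $\EE|_Y\to\LL_Y\to I/I^2[1]$ gives a composition
\begin{equation}\label{iso}
\cO_Y\xrightarrow{\ \theta\ }(\EE\otimes\EE)|_Y[-2]\To I^2/I^3.
\end{equation}
\emph{This composition is zero.} Its vanishing is the isotropy of the intrinsic normal cone \cite[Section 1]{P1}, and can be checked \'etale locally on $\cM$. By Park's Darboux theorem \cite[Theorems B and D]{P2}, near each closed point the $(-2)$-shifted symplectic stack underlying $\cM$ is \'etale locally modelled on an invariant isotropic section $s$ of an orthogonal bundle. In such a model \eqref{iso} is the class of $q(s,s)=0$. Park's theorems hold relative to $B$. There $q(s,s)$ is the pairing of $\ch_2$ with the volume form, which vanishes because $c$ is Hodge.

Choose an affine bundle $p\colon M'\to M$ with $M'$ affine \cite{J}, and set $\cM':=\cM\times_MM'$. Choose a splitting of $\LL_{M'}\to\Omega_p$. Then $\LL_{\cM'}=\LL_\cM\oplus\Omega_p$, and we get a self-dual oriented obstruction theory
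$$
\EE'\ :=\ \EE\oplus\Omega_p\oplus\Omega_p^*[2]\To\LL_{\cM'}
$$
which is zero on the last summand. The analogue of \eqref{iso} for $\EE'$ equals the one for $\EE$, so it also vanishes.

Let $Y\to\cM'$ be the frame bundle of $\pi_*\cF(j)$ for some $j\gg0$, or a fibre product of several such bundles. Then $\cM'=[Y/G]$, where $Y$ is an affine scheme and $G$ is a product of general linear groups. The scalar automorphisms form the diagonal subgroup $\C^*\subset G$. Equivariant bundles on $Y$ are projective objects in the category of equivariant sheaves.

\subsection{Charts}
For $F$ as in \eqref{poly}, we say that a representation of $\Aut F$ has \emph{quiver type} if it embeds in a direct sum of copies of the $\Hom(\C^{m_i},\C^{m_j})$.

\begin{Def}
A \emph{chart} consists of the above choices, a triple $(V,E,s)$ as in Section \ref{quot} with $Z(s)=Y$, and an isomorphism
\begin{equation}\label{res}
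\EE'\ \cong\ \big\{\g\To T_V\To E^*\xrightarrow{\ ds\ }\Omega_V\To\g^*\big\}\big|_Y
\end{equation}
respecting the dualities, orientations\footnote{We match orientations of \eqref{res} and $E$ as in \cite[Proposition 4.2]{OT}, with the complex $\{\g\to T_V\}$ in place of the bundle $T$ used there.} and maps to $\LL_{\cM'}$. We require $\C^*$ to act trivially on $V$ and $E$, and $T_yV$ to have quiver type for all $y\in Y$ with closed orbit.
\end{Def}

We always apply Section \ref{quot} to the group $G/\C^*$. The space called $M$ there is now $M'$, and $k=\frac12\vd+\rk\Omega_p$.

To \emph{shrink} a chart is to base change it by an affine \'etale map to $U=V\git G$ which is an isomorphism over $M'$. This can remove any closed invariant subset of $V$ disjoint from $Y$.

\begin{Lemma}\label{extend}
After shrinking, any equivariant bundle on $Y$ extends to $V$, and any isomorphism over $Y$ between equivariant bundles on $V$ extends to an isomorphism over $V$.
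\end{Lemma}

\begin{proof}
Write the bundle as the image of an equivariant idempotent on a trivial bundle, and lift this to an equivariant endomorphism over $V$. Its characteristic polynomial has coefficients in $\cO(U)$ and has the form $t^i(t-1)^j$ on each component of $M'$. By Hensel's lemma this coprime factorisation extends after shrinking. The corresponding generalised eigenbundle is the extension we want. Equivariant maps extend because $G$ is reductive, and invertibility is an open condition.
\end{proof}

The next lemma is in the spirit of Procesi's embedding theorem \cite{Pr}.

\begin{Lemma}\label{embed}
If $G=GL(\nu)$ then $Y$ has an equivariant closed embedding in $\gl(\nu)^{\oplus a}$ for some $a$.
\end{Lemma}

\begin{proof}
Let the components of $\psi\colon Y\to\gl(\nu)^{\oplus a}$ generate the $\cO(M')$-module of equivariant maps $Y\to\gl(\nu)$. Include among them scalar matrices which generate the algebra $\cO(M')$. Then $\psi$ induces a closed embedding of quotients, and every equivariant map $Y\to\gl(\nu)$ factors through $\psi$.

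Let $y\in Y$ have closed orbit and stabiliser $H=\Aut F$. The components of $\psi(y)$ span $\gl(\nu)^H$. This is a semisimple algebra with commutant $\End F$. So $\psi(y)$ has closed orbit and stabiliser $H$.

The normal space $S=T_yY/T_y(Gy)$ is the sum of $\Ext^1(F,F)$ and a trivial representation, so it has quiver type. Hence the $H$-maps $S\to\gl(\nu)$ have no common kernel. Each is the derivative of an equivariant map $Y\to\gl(\nu)$ vanishing on $Gy$. So $\psi$ is unramified along all closed orbits, and therefore everywhere.

Thus $\psi$ is quasi-finite, preserves closed orbits and is finite on quotients. It is therefore finite \cite[Proposition 6.4]{Al}. Its fibre over each $\psi(y)$ as above is the reduced point $y$. The support of the cokernel of $\cO\to\psi_*\cO_Y$ is closed and invariant and contains no closed orbit, so it is empty.
\end{proof}

\begin{Prop}\label{moves}
Charts exist. They also exist in families, with $V\to B$ smooth, and the fibres of a relative chart are charts. Any two charts are connected by a sequence of the following moves and their inverses:
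\begin{enumerate}
\item shrinking, or changing the presentation of the stack $[V/G]$,
\item base change to the total space of a vector bundle on $U$,
\item stabilisation,
\item passing between two fibres of a relative chart for the constant family over $\C$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Existence.} Take $V$ from Lemma \ref{embed}. In a family take its product with $B$, and use relative differentials in what follows. Let $I$ be the ideal of $Y$, and let $K=\{\Omega_V|_Y\to\g^*\}$ in degrees $0,1$. Then $K$ is a subcomplex of
$$
\LL_{\cM'}\ =\ \{I/I^2\To\Omega_V|_Y\To\g^*\}.
$$
The cone of $\EE'\to\LL_{\cM'}$ lies in degrees $\le-2$, so the inclusion lifts uniquely to $\kappa\colon K\to\EE'$. For degree reasons, the transpose $\kappa^\dagger\colon\EE'\to K^\vee[2]$ factors uniquely through $\operatorname{Cone}(\kappa)$.

At each point $\kappa$ is bijective on $h^1$ and surjective on $h^0$. So $\kappa^\dagger$ is bijective on $h^{-3}$ and injective on $h^{-2}$. The fibre of $\operatorname{Cone}(\kappa)\to K^\vee[2]$ thus has pointwise cohomology only in degree $-1$, and is $E^*[1]$ for a bundle $E$ on $Y$. This represents $\EE'$ by a complex with the terms of \eqref{res}, in which $\kappa$ includes the last two terms and $\kappa^\dagger$ projects to the first two.

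We will use the following observation twice.
\begin{quote}
$(*)$ A quasi-isomorphism between two such complexes, commuting up to homotopy with the inclusions and projections, is homotopic to a chain isomorphism which is the identity on the four outer terms.
\end{quote}
Indeed, the homotopy which corrects the last two terms changes the map only in degrees $\ge-1$. The one which corrects the first two changes it only in degrees $\le-1$. The middle component is then invertible because the cone is acyclic.

Apply $(*)$ to $\theta$ and average with the transpose. The middle component is a nondegenerate symmetric form $q\colon E\to E^*$. Similarly, represent the obstruction theory by a chain map which is the identity on $K$. Its other component $E^*\to I/I^2$ is onto.

By Lemma \ref{extend} we may extend $E$ and $q$ to $V$ and lift this surjection to an invariant section $s\colon E^*\to I$. After shrinking, $s$ generates $I$. The vanishing of \eqref{iso} says that $q(s,s)\in I^3$. So $q(s,s)=q'(s,s)$ for an invariant symmetric form $q'$ with coefficients in $I$. Replacing $q$ by $q-q'$ and shrinking makes $s$ isotropic for a nondegenerate form. The orientation extends once we adjoin the square root of a function on $U$ which equals 1 on $M'$. If $E$ has rank zero we stabilise by a trivial line bundle.\smallskip

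\emph{Comparison.} Take two charts. The fibre product of the two affine bundles is a vector bundle over each of them. These vector bundles extend over $U$ after shrinking, so move (2) lets us assume that $M'$ is the same for both. Two splittings of $\LL_{M'}\to\Omega_p$ are joined by a line of splittings. Applying the existence statement over this line, move (4) reduces us to comparing charts with the same splitting. Passing to frame bundles of extensions of the $\pi_*\cF(j)$, move (1) lets us assume that $Y$ and $G$ agree.

Embed $Y$ diagonally in $V_1\times V_2$, and extend $T_{V_2}|_Y$ to a bundle $W$ on $V_1$. Differentiation along $V_2$ maps the ideal of $Y$ onto $\Omega_{V_2}|_Y$. Lifting $W^*\to\Omega_{V_2}|_Y$ to this ideal gives an equivariant map
$$
V_1\times V_2\To\mathrm{Tot}(W)
$$
which is the identity on $Y$ and \'etale along it. By Luna's fundamental lemma \cite{Lu}, near $Y$ this map is a shrinking. The same holds with $V_1$ and $V_2$ exchanged. So moves (1) and (3) let us assume $V_1=V_2$.

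Now $(*)$ identifies the two complexes \eqref{res}, and Lemma \ref{extend} identifies the bundles $E_1$ and $E_2$ on $V$. Set $q_t=(1-t)q_1+tq_2$ and $s_t=(1-t)s_1+ts_2$. For every $t$ these define chain maps over $Y$ representing $\theta$ and the obstruction theory. So near $Y\times\C$ the form $q_t$ is nondegenerate and $s_t$ generates $I$. Moreover $q_t(s_t,s_t)$ lies in $I^3[t]$ and vanishes at $t=0,1$, so it lies in $t(1-t)I^3[t]$. We may therefore correct $q_t$ as before without changing it at $t=0,1$. This connects the two charts by moves (1) and (4).
\end{proof}

Over $U^\circ$, a chart gives the self-dual resolution $\{T_{U^\circ}\to E^\circ\to\Omega_{U^\circ}\}$ of $\tau^{[-2,0]}\EE'$. Another is the sum of $\Omega_p\oplus\Omega_p^*[2]$ and a resolution pulled back from $M^s$, for which the cone is also pulled back from $M^s$. The classes of \cite{OT} are independent of the resolution. So, for the induced orientation of $M^s$,
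\begin{equation}\label{stable}
\se(E^\circ,s)[U^\circ]\ =\ p^*[M^s]^\vir,\qquad
\sqrt D\cdot\sqrt{\mathfrak e}\,(E^\circ,s)[\cO_{U^\circ}]\ =\ p^*\wh\cO^{\,\vir}_{M^s}.
\end{equation}
Here $D:=\det\Omega_V\otimes\det\Omega_p^*$, its square root is that of \cite[Lemma 5.1]{OT}, and $\sqrt{\mathfrak e}$ denotes specialisation to the normal cone followed by the operator of \cite[Definition 5.8]{OT}.

\section{Framed classes}\label{framed}

Fix a chart. A \emph{framing} is an equivariant bundle $R$ on $V$ whose fibre at each closed point \eqref{poly} of $\cM'$ is a direct sum of copies of the $\C^{m_i}$, in which every $i$ occurs. Let $r=\rk R$. Let
$$
f\ \colon\ Z_R\ :=\ \mathrm{Tot}(R)\git_{\det R}\,G\To U
$$
be the GIT quotient. It is projective over $U$ because $\C^*$ acts on $R$ with weight one.

\begin{Lemma}\label{free}
After shrinking, $G$ acts freely on the semistable locus of $\mathrm{Tot}(R)$. Over $U^\circ$ the map $f$ is a bundle of projective spaces with relative tangent bundle $R/\cO$. If $R'$ is another framing then $Z_R\subset Z_{R\oplus R'}$ is the transverse zero locus of the tautological section of $R'$.
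\end{Lemma}

\begin{proof}
The statements are \'etale local on $U$. By Luna's slice theorem we may replace $G$ by $\prod GL(m_i)$, replace $V$ by a representation of quiver type, and replace $R$ by its fibre. A point of $\mathrm{Tot}(R)$ is then a representation of a quiver on the spaces $\C^{m_i}$, together with some vectors in these spaces. The character $\det R$ is positive on every factor $GL(m_i)$. So by King's criterion \cite{Ki}, the point is semistable if and only if the vectors generate the representation. All three claims follow.
\end{proof}

Thus $Z_R$ is smooth, equivariant bundles descend to it, and
$$
\beta_R\ :=\ c_{r-1}(R)\cap[Z_R]\ =\ e(R/\cO)\cap[Z_R]
$$
makes $(Z_R,E)$ a model of degree $r$. Writing $\mathfrak e$ for the $K$-theoretic Euler class, define classes on $M$ by
\begin{align*}
p^*[M]_R\ &:=\ [\beta_R],\\
p^*\wh\cO_R\ &:=\ f_*\Big(\mathfrak e(R/\cO)\cdot\sqrt D\cdot\sqrt{\mathfrak e}\,(E,s)[\cO_{Z_R}]\Big).
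\end{align*}

\begin{Prop}\label{add}
These classes depend only on $R|_{\cM'}$. They are additive in $R$, invariant under the moves of Proposition \ref{moves}, and commute with restriction to the fibres of a relative chart. On $M^s$ they are $r$ times the Oh-Thomas classes.
\end{Prop}

\begin{proof}
The first claim follows from Lemma \ref{extend}. For additivity we have
$$
c_{r+r'-1}(R\oplus R')\ =\ c_{r-1}(R)\,e(R')+e(R)\,c_{r'-1}(R').
$$
By Lemma \ref{free} this gives
\begin{equation}\label{betasum}
\beta_{R\oplus R'}\ =\ \beta_R+\beta_{R'}\quad\text{in }A_*(Z_{R\oplus R'}).
\end{equation}
In $K$-theory, $\mathfrak e(R/\cO)$ is the derivative of $-\sum_i(-y)^i\Lambda^iR^*$ at $y=1$. So the Leibniz rule gives the corresponding identity.

Moves (1) and (2) preserve the classes by compatibility with flat pullback. Restriction to fibres, and hence move (4), is handled by bivariance and its $K$-theoretic version \cite[Proposition 5.10]{OT}. Near the zeros of $s$, move (3) replaces $Z_R$ by the total space of $W$ over it. So \eqref{sum} shows that $[M]_R$ is unchanged. In $K$-theory \eqref{sum} acquires a factor $\sqrt{\det W}$, as in the proof of \cite[Proposition 5.10]{OT}. It cancels the change in $\sqrt D$.

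Over $U^\circ$ both $e(R/\cO)$ and $\mathfrak e(R/\cO)$ push forward to $r$. So the last claim follows from \eqref{stable}.
\end{proof}

Call a vector bundle $\alpha$ on $X$ \emph{positive} if $F\otimes\alpha$ is globally generated and has no higher cohomology for all $F\in\cM$. If $\alpha\ne0$ is positive then
$$
R_\alpha\ :=\ \pi_*(\cF\otimes\alpha)
$$
extends to a framing. A short exact sequence of positive bundles gives a split exact sequence over $\cM'$.

Positive bundles are closed under extensions, and under cokernels of inclusions of positive subbundles. Any bundle has a finite right resolution by them: embed it as a subbundle of some $\cO_X(j)^{\oplus a}$ with $j\gg0$, repeat with the quotient, and stop after four steps. By the resolution theorem their Grothendieck group is $K^0(X)$. Therefore
$$
[M]^\vir_\alpha:=[M]_{R_\alpha},\qquad\wh\cO^{\,\vir}_{M,\alpha}:=\wh\cO_{R_\alpha}
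$$
extend linearly to all $\alpha\in K^0(X)$. The same argument works over $B$. Propositions \ref{moves} and \ref{add} now give all of Theorem A except the last formula.

\subsection*{Virtual Riemann-Roch}
Let $J\subseteq Z_R$ be the zero locus of $s$, and set $[J]^\vir=\se(E,s)[Z_R]$. We use the identity $\sqrt\td\,(T+T^*)=\td(T)\,\ch\sqrt{\det T^*}$. With it, \cite[Theorem 6.1]{OT} applied to $J$ reads
$$
\tau_J\big(\sqrt{\mathfrak e}\,(E,s)[\cO_{Z_R}]\big)\ =\ \td(T_{Z_R})\,\sqrt\td\,(E)^{-1}\cap[J]^\vir.
$$
Put $T=T_V-\g-\Omega_p^*\in K^0(J)$. Then
$$
T_{Z_R}=T+\Omega_p^*+R,\qquad D=\det T^*,\qquad T^\vir=T+T^*-E.
$$
Also $\td(R)\,\ch\,\mathfrak e(R/\cO)=c_{r-1}(R)$. Since $\tau$ commutes with $f_*$ and $\tau_{M'}\circ p^*=\td(\Omega^*_p)\,p^*\circ\tau_M$ \cite[Theorem 18.2]{F}, we obtain
\begin{equation}\label{RR}
p^*\tau_M(\wh\cO_R)\ =\ f_*\Big(\sqrt\td\,(T^\vir)\,c_{r-1}(R)\cap[J]^\vir\Big).
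\end{equation}
For $R=R_\alpha$, the right hand side is the pullback of the class written $\sqrt\td\,(T^\vir)\cap[M]^\vir_\alpha$ in Theorem A. This completes its proof.

\section{Virtual cycle}\label{main}

We now prove Theorem B. If $\vd<0$ the Chow group is zero, so suppose $\vd\ge0$. Write the numerical class of $c$ as $dc_0$, where $d>0$ and $c_0$ is primitive in the numerical Grothendieck group of $X$.

\begin{Lemma}\label{small}
Suppose $\cM$ is generic, $\vd\ge0$ and $\vd\ne2$. Then every chart is semismall. It is small unless
\begin{equation}\label{exc}
M^s\ne M,\qquad d=2\qquad\text{and}\qquad\chi(c_0,c_0)=-1,
\end{equation}
in which case $\vd=6$. A relative chart is semismall if all fibres satisfy the hypotheses, and small if moreover none satisfies \eqref{exc}.
\end{Lemma}

\begin{proof}
If $M^s=M$ then $U^\circ$ is a neighbourhood of $M'$ and there is nothing to prove. Otherwise $d\ge2$ by genericity. Since $\vd=2-d^2\chi(c_0,c_0)$, the integer $\epsilon:=-\chi(c_0,c_0)$ is then at least 1.

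Let $y\in Y$ lie over a closed point $F$. By Luna's slice theorem, every closed orbit near $Gy$ contains a point $x$ with the following properties. Its stabiliser $H$ is a subgroup of $\Aut F$ containing the scalars. The fibres of $T_V$ and $E$ at $x$ are isomorphic, as representations of $H$, to those at $y$. Decompose
$$
F\ =\ \bigoplus\nolimits_{a=1}^jW_a\otimes F'_a
$$
according to the distinct irreducible representations $W_a$ of $H$. Each $F'_a$ is a sum of copies of the $F_i$, so has numerical class $d_ac_0$ for some integer $d_a\ge1$. Thus $d=\sum_ad_a\dim W_a$.

We have $\dim S^H=\dim(T_xV)^H-\dim\g^H+\dim\mathfrak h^H$. By Schur's lemma $\mathfrak h^H$ acts by scalars on each $W_a$, so its dimension is at most $j$. Taking $H$-invariants in \eqref{res} therefore gives
$$
\delta\ \le\ j-\tfrac12\sum\nolimits_a\chi(F'_a,F'_a)+\rk\Omega_p,
$$
that is,
$$
k-\delta\ \ge\ \frac\epsilon2\Big(d^2-\sum\nolimits_ad_a^2\Big)-(j-1).
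$$
Suppose $H\ne\C^*$. If $j=1$ then $\dim W_1\ge2$ and the right hand side is positive. If $j\ge2$ then $d^2-\sum d_a^2\ge j(j-1)$, with equality only if $d=j$. So the right hand side is at least $(j-1)(\frac12\epsilon j-1)\ge0$, and it vanishes only if $\epsilon=1$ and $d=j=2$.

In a relative chart $k$ and $\delta$ are both one more than on the fibre.
\end{proof}

\subsection*{Small case}
Suppose \eqref{exc} does not hold. Using Theorem \ref{key}, define $[M]^\vir$ by
$$
p^*[M]^\vir\ :=\ [V,E,s].
$$
All charts are small, so Propositions \ref{props} and \ref{moves} show that this is independent of the chart. By Theorem \ref{key} and \eqref{stable} it restricts to $[M^s]^\vir$. For positive $\alpha$ the model $\beta_{R_\alpha}$ has degree $\langle\alpha,c\rangle$. So Theorem \ref{key} gives \eqref{divide} for such $\alpha$, and then for all $\alpha$ by linearity.

\subsection*{Virtual dimension six}
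The following construction covers \eqref{exc}. We give it for any generic $\cM$ with $\vd=6$, and it applies equally to a relative chart.

By Lemmas \ref{dimN} and \ref{small}, after shrinking we have $\dim N\le k+\ell$. So $A_{k+\ell}(N)$ is the free $\ZZ$-module on the components of $N$ of that dimension. The coefficients of a class in it can be computed \'etale locally on $U$. For nonzero positive $\alpha$ set
$$
\zeta\ :=\ \frac{\Theta(\beta_{R_\alpha})}{\langle\alpha,c\rangle}\ \in\ A_{k+\ell}(N)\otimes\Q.
$$

\begin{Lemma}\label{zeta}
After shrinking, $\zeta$ lies in $A_{k+\ell}(N)$, and any two choices of $\alpha$ give the same $\zeta$.
\end{Lemma}

\begin{proof}
Work on a Luna slice at a closed point \eqref{poly}. Since $\chi(c,c)=-4$, either $\Aut F=\C^*$, or $\sum m_i=2$ and each $F_i$ has class $c/2$. Let $R_0$ be the framing on the slice induced by the representation $\bigoplus\C^{m_i}$. It has rank 1 or 2.

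At our closed point $R_\alpha$ is a direct sum of copies of $R_0$, so the same is true over a neighbourhood in the quotient. The definition \eqref{Theta} commutes with \'etale base change and with pushforward along closed embeddings of models. So \eqref{betasum} shows that over this neighbourhood
$$
\zeta\ =\ \Theta(\beta_{R_0})/\rk R_0.
$$
This has $\ZZ$ coefficients and does not involve $\alpha$.
\end{proof}

Define $p^*[M]^\vir:=\Phi(\zeta)$. By Proposition \ref{factor} it satisfies \eqref{divide}.

If the chart is small, the proof of Theorem \ref{key} gives $\Theta(\beta_{R_\alpha})=\langle\alpha,c\rangle\Theta(\beta_1)$ in a torsion free group. So $\zeta=\Theta(\beta_1)$, and we recover the previous definition. The same argument over $U^\circ$ shows that $[M]^\vir$ always restricts to $[M^s]^\vir$.

In the case \eqref{exc} there is a sheaf $F_1$ of class $c_0$. For $\alpha=[F_1]^\vee$ we have $\langle\alpha,c\rangle=-2$. So \eqref{divide} gives $[M]^\vir=-\frac12[M]^\vir_\alpha$, which is independent of the chart by Theorem A.

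\subsection*{Deformation invariance}
Take a family whose fibres are all generic, and a relative chart for it. If $\vd\ne6$ the chart is small. Its class restricts to the virtual cycle of each fibre by Proposition \ref{props}(2).

If $\vd=6$ we use the class $\Phi(\zeta)$ of the relative chart. Both $\Theta$ and $\Phi$ commute with Gysin restriction to a fibre. The group containing the class $\zeta$ of a fibre is torsion free, so the relative $\zeta$ restricts to that class. Hence $\Phi(\zeta)$ restricts to the virtual cycle of each fibre. This completes the proof of Theorem B.

\subsection*{Nongeneric polarisations}
Genericity can always be achieved by varying the GIT stability condition.

\begin{Prop}\label{perturb}
Any $\cM$ has a generic open substack $\cM^\gamma$ whose good moduli space $M^\gamma$ is projective over $M$ and isomorphic to it over $M^s$.
\end{Prop}

\begin{proof}
Pairs consisting of a sheaf in $\cM$ and an idempotent endomorphism form a stack of finite type. So only finitely many numerical classes occur as direct summands of sheaves in $\cM$. Choose $\gamma\in K^0(X)$ with $\langle\gamma,c\rangle=0$ which pairs nontrivially with each of these classes that is not proportional to $c$.

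Let $\cM^\gamma$ be the semistable locus, relative to $M$, of the line bundle $L=\det R\pi_*(\cF\otimes\gamma)$. Its good moduli space is the relative GIT quotient, which is projective over $M$. The scalars act trivially on $L$, so nothing changes over $M^s$.

At a closed point \eqref{poly} of $\cM^\gamma$, some positive power of $L$ has a nonvanishing local section. So the character $\prod_i\det_i^{\,\chi(F_i\otimes\gamma)}$ by which $\Aut F$ acts on $L$ is trivial. By the choice of $\gamma$, each $F_i$ is then proportional to $c$.
\end{proof}

For $\vd\ne2$, pushing forward $[M^\gamma]^\vir$ therefore extends the Oh-Thomas cycle over $M$, with $\ZZ$ coefficients, for any polarisation. This extension may depend on $\gamma$.

\section{Virtual dimension two}\label{two}

We finish by showing that \eqref{divide} can fail when $\vd=2$. Let $X_3$ be a projective Calabi-Yau 3-fold containing a plane $\Pi\cong\mathbb P^2$. For example, take the crepant resolution of the quotient of the cube of the Fermat elliptic curve by the diagonal $\mathbb Z/3$. Let $C$ be an elliptic curve and set $X=X_3\times C$.

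The normal bundle of $\Pi$ is $\cO(-3)$, so $\Ext^*_{X_3}(\cO_\Pi,\cO_\Pi)=\C\oplus\C[-3]$. Hence, for torsion sheaves $T,T'$ on $C$,
$$
\Ext^i_X(\cO_\Pi\boxtimes T,\ \cO_\Pi\boxtimes T')\ =\ \Ext^i_C(T,T')\qquad\text{for }i\le2.
$$
It follows that the sheaves $\cO_\Pi\boxtimes T$ are closed under deformations and extensions, and that their obstruction spaces vanish. They are semistable for any polarisation, with stable factors $\cO_{\Pi\times\{x\}}$.

Those with $T$ of length $d$ therefore form a connected component $\cM$ of the stack of semistable sheaves. It is generic, has $\vd=2$, and has good moduli space $M=\Sym^dC$. Since it is smooth with zero obstruction spaces, it is orientable.

\begin{Prop}
Let $\alpha=[\cO_X]$, so that $\langle\alpha,c\rangle=d$. Let $\eta$ be the class of the divisor $x+\Sym^{d-1}C$ in $M$. Then
$$
\int_{[M]^\vir_\alpha}\eta\ =\ \pm1.
$$
So if $d$ is not a power of 2, no class in $A_1(M,\ZZ)$ satisfies \eqref{divide}.
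\end{Prop}

\begin{proof}
The bundle $\cO_X$ is positive for $\cM$, and $R_\alpha$ has fibre $H^0(T)$. Up to a trivial stabilisation we may take the chart $V=Y$, $E=0$. The framed space then parametrises sheaves $T$ with a generating section. So it is the pullback to $M'$ of $\mathrm{Hilb}^dC=\Sym^dC$, and $R_\alpha$ is the tautological bundle $\cO^{[d]}$. Thus
$$
[M]^\vir_\alpha\ =\ \pm\,c_{d-1}\big(\cO^{[d]}\big)\cap[\Sym^dC].
$$

The pullback of $\cO^{[d]}$ to $C^d$ has a filtration with quotients $\cO(-\sum_{i<j}\Delta_{ij})$ for $j=1,\dots,d$. Its $(d-1)$th Chern class is therefore
$$
(-1)^{d-1}\prod_{j=2}^d\sum_{i<j}\Delta_{ij}\ =\ (-1)^{d-1}(d-1)!\,[\Delta],
$$
where $\Delta$ is the small diagonal. The pullback of $\eta$ has degree $d$ on $\Delta$, and $C^d\to\Sym^dC$ has degree $d!$. So the integral is $\pm1$.
\end{proof}

Over $\Q$, the calculation shows that $[M]^\vir_\alpha/\langle\alpha,c\rangle$ is $\pm1/d^2$ times the class of the diagonal $C\subset\Sym^dC$. The same multiple cover coefficient appears for Calabi-Yau 3-folds in \cite{JS}.

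\begin{thebibliography}{BKLT}

\bibitem[Al]{Al} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem[BX]{BX} S. Bai and G. Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov-Witten type invariants}, arXiv:2201.02688.

\bibitem[BKLT]{BKLT} A. Bojko, N. Kuhn, H. Liu and F. Thimm, \emph{Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515.

\bibitem[BJ]{BJ} D. Borisov and D. Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi-Yau four-folds}, Geom. Topol. \textbf{21} (2017), 3231--3311.

\bibitem[FO]{FO} K. Fukaya and K. Ono, \emph{Floer homology and Gromov-Witten invariant over integer of general symplectic manifolds: summary}, Adv. Stud. Pure Math. \textbf{31} (2001), 75--91.

\bibitem[F]{F} W. Fulton, \emph{Intersection theory}, second edition, Springer (1998).

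\bibitem[J]{J} J.-P. Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341} (1973), 293--316.

\bibitem[Jo]{Jo} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem[JS]{JS} D. Joyce and Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. \textbf{217} (2012).

\bibitem[JU]{JU} D. Joyce and M. Upmeier, \emph{Bordism categories and orientations of moduli spaces}, arXiv:2503.20456.

\bibitem[KP]{KP} Y.-H. Kiem and H. Park, \emph{Localizing virtual cycles for Donaldson-Thomas invariants of Calabi-Yau 4-folds}, arXiv:2012.13167.

\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'emoire \textbf{33} (1973), 81--105.

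\bibitem[MR]{MR} S. Meinhardt and M. Reineke, \emph{Donaldson-Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. \textbf{754} (2019), 143--178.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. \textbf{1972}, Springer (2009).

\bibitem[OT]{OT} J. Oh and R. P. Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023), 1333--1409. arXiv:2009.05542.

\bibitem[P1]{P1} H. Park, \emph{Virtual pullbacks in Donaldson-Thomas theory of Calabi-Yau 4-folds}, arXiv:2110.03631.

\bibitem[P2]{P2} H. Park, \emph{Shifted symplectic pushforwards}, arXiv:2406.19192.

\bibitem[Pr]{Pr} C. Procesi, \emph{A formal inverse to the Cayley-Hamilton theorem}, J. Algebra \textbf{107} (1987), 63--74.

\end{thebibliography}

\end{document}
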